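\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\E}{\mathrm E}
\newcommand{\PP}{\mathrm P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\ttR}{\mathtt R}
\newcommand{\ttB}{\mathtt B}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Lim}{\limsup_{\mu,k\to0}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[The scaling limit of first-in-first-match]{Spatial Matchings with Patient Particles:\\ The Scaling Limit of First-in-First-Match}
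\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Red and blue particles arrive in $\R^d$ at unit rate. Each is matched to the oldest waiting particle of the other color within distance one, if there is any, and waiting particles renege at rate $\mu>0$. Manjrekar constructed a stationary regime for this process. We show that it is unique and that no boundary condition breaks the symmetry of the colors. Our main result describes it as $\mu\to0$, in every dimension. The excess of red over blue particles converges, after rescaling, to the stationary damped stochastic heat equation, whose marginal is the massive Gaussian free field. With $D=D(d)\in(0,\infty)$ the diffusion constant, the density of waiting particles is asymptotic to $(\pi^2D\mu)^{-1/4}$ for $d=1$ and to $(\log(1/\mu)/(2\pi^2D))^{1/2}$ for $d=2$. For $d\ge3$ it has a finite limit.
\end{abstract}
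\maketitle

\section{Introduction}

Let red ($\ttR$) and blue ($\ttB$) particles arrive in $\R^d$, $d\ge1$, as two independent Poisson processes of unit intensity in space and time. A new particle inspects the particles of the other color that wait at distance less than one from it. If there are any, it picks the oldest and the two leave. Otherwise it waits where it arrived. Every waiting particle reneges at rate $\mu>0$. The state $\eta_t$ is the collection of waiting particles, ordered by arrival. This is the first-in-first-match (FIFM) process of Manjrekar \cite{M}, who found its steady state on compact domains and constructed a stationary regime on $\R^d$.

We determine what this regime looks like when $\mu$ is small. By a change of time, this is the same as a large arrival rate with fixed patience. Let $q_t=\eta^\ttR_t-\eta^\ttB_t$ be the signed measure of waiting particles. Theorem~\ref{thm:main} shows that, on the length scale $\mu^{-1/2}$ and the time scale $\mu^{-1}$, it converges to the stationary solution of
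\begin{equation}\label{eq:she}
 \partial_tY=D\Delta Y-Y+\sqrt2\,\dot{\mathsf W},
\end{equation}
where $\dot{\mathsf W}$ is space-time white noise and $D\in(0,\infty)$ depends only on $d$. The particles never move, so the diffusion is produced by the matching rule alone. The same theorem gives the stationary density $\rho(\mu)$ of waiting particles:
\begin{equation}\label{eq:density}
 \rho(\mu)\sim
 \begin{cases}
  (\pi^2D\mu)^{-1/4},& d=1,\\[2pt]
  \big(\log(1/\mu)/(2\pi^2D)\big)^{1/2},& d=2,\\[2pt]
  \rho_0(d)\in(0,\infty),& d\ge3,
 \end{cases}
 \qquad\text{as }\mu\to0 .
\end{equation}
This also determines the mean sojourn time $\rho/2$ and the fraction $\mu\rho/2$ of arrivals that are lost.

\subsection{Motivation and previous work}

The process models a two-sided market, such as ride sharing, in which only nearby agents can trade. It is a spatial version of first-come-first-served bipartite matching \cite{CKW,ABMW}. Its steady state on a compact domain has a product form and satisfies an FKG inequality \cite{M}. The normalizing constant is not explicit, and the formula does not reveal how many agents wait in a large market. As far as we know, even the order of $\rho(\mu)$ was unknown in every dimension.

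Guided by the Widom--Rowlinson model \cite{WR}, Manjrekar asked whether the color symmetry can be broken. He also asked how his stationary regime relates to the limits obtained with red and blue boundary conditions \cite[Sections 2.4 and 4]{M}. Theorem~\ref{thm:unique} shows that all these laws coincide. This part is short. It adds a spatial weight to the coupling of \cite[Theorem 3.2]{M}, which builds on \cite{BMN}; see \cite{ABMW,MBM} for the underlying sub-additivity property.

The role of dimension two in \eqref{eq:density} agrees with predictions in physics for the reaction $A+B\to0$ between diffusing particles with random input \cite{CKS}. Without input, that reaction was analyzed rigorously in \cite{BL}.

We prove our main result by viewing the product form as a random interface. For lattice interfaces with uniformly convex potentials, the Gaussian free field limit is due to Naddaf and Spencer \cite{NS}, and its dynamic version to Giacomin, Olla and Spohn \cite{GOS}. More recent work covers variance bounds for degenerate potentials \cite{Da}, a class of non-convex potentials \cite{BCS}, and Lipschitz surfaces on the triangular lattice \cite{OA}. These results do not apply here. Our interface lives in the continuum, the Hessian of its energy is a singular measure, and its dynamics is not a Langevin dynamics.

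We borrow three general ideas. The first is to bound variances by duality and the Bochner formula \cite{HS,CFM,BC}. The second is to handle degenerate coefficients by combining the Sobolev and H\"older inequalities, as in \cite{ADS}. The third is the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}, which replaces a current by a linear function of the slow field.

Section~\ref{sec:compact} introduces the interface on a torus and gives estimates that are uniform in the volume and in $\mu$. Section~\ref{sec:euclid} contains the results on $\R^d$. Two longer proofs are given in the appendices.

\subsection{Notation}

We write $B(x,r)$ for open balls, $B(x)=B(x,1)$ and $B=B(0)$. The centered cube of side $m$ is $\Lambda_m$, volume is $|\cdot|$, and $t_\pm=\max(\pm t,0)$. The standard basis is $\mathbf n_1,\dots,\mathbf n_d$. A point $(x,h)$ is \emph{over} $A$ if $x\in A$. For a measure or a function $Y$, we let $Y[f]$ be the integral of $f$ against $Y$.

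The torus is $\T=(\R/L\mathbb Z)^d$, with $L\ge1/\mu$ an integer. Put $e_k(x)=e^{ik\cdot x}$ for $k\in(2\pi/L)\mathbb Z^d$. A translation-stationary random linear functional $Y$ has the \emph{structure factor} $S_Y(k)=L^{-d}\Var Y[e_k]$, and for real $f$,
\[
 \Var Y[f]=L^{-d}\sum_kS_Y(k)|\hat f(k)|^2,\qquad \hat f(k)=\int fe_{-k}.
\]

Except in Section~\ref{sec:unique}, $\mu$ is small, and constants $c,C$ and those implicit in $\lesssim$ do not depend on $\mu$ or $L$. For a random variable, $Y=O(a)$ means that for each $p<\infty$ we have $\|Y\|_p\le C_pa$ for all small enough $\mu$. On the torus, a limit as $\mu\to0$ is always taken after $L\to\infty$. To avoid subsequences, the limit in $L$ is taken along a fixed free ultrafilter. Finally, $\Lim$ stands for $\lim_{k_0\to0}\limsup_{\mu\to0}\lim_L\sup_{|k|\le k_0}$.

\section{The Matching Process on Compact Domains}\label{sec:compact}

\subsection{The Product Form as a Random Interface}

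Let $\bar\lambda$ be a finite non-atomic arrival measure on locations and colors. Let $N(x_1,\dots,x_i)$ be the set of arrivals compatible with one of $x_1,\dots,x_i$. On lists containing no compatible pair, the steady state has a density with respect to $\oplus_n\bar\lambda^n$ proportional to
\begin{equation}\label{eq:product}
 \prod_{i=1}^n\frac1{\bar\lambda(N(x_1,\dots,x_i))+i\mu}
 =\int_{t_1>\dots>t_n>0}\exp\Big(-\mu\sum_it_i-\int a\,d\bar\lambda\Big)dt,
\end{equation}
where $a(y)=\max(\{0\}\cup\{t_i:y\in N(x_i)\})$. The left side is \cite[Corollary 2.4]{M}.

We check it for general $\bar\lambda$. By the last factor of the product, the flow out of a state by departures equals the flow into it by accepted arrivals. Inserting an admissible particle $x$ with label $t$ multiplies the integrand by $e^{-\mu t-A(t)}$, where $A(t)=\int_{N(x)}(t-a)_+d\bar\lambda$. This particle leaves at rate $\mu+A'(t)$. Since $\int_0^\infty(\mu+A')e^{-\mu t-A}dt=1$, the flow in by departures equals the flow out by accepted arrivals.

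Now take unit arrival rates on $\T$. Let $\omega$ (the red points) and $\omega'$ (the blue points) be independent Poisson processes on $\T\times\R$ with intensities $e^{-\mu h_+}dx\,dh$ and $e^{-\mu h_-}dx\,dh$. We call $h$ the height. Let $\PP$ be their law conditioned on the event that
\[
 h<h'\quad\text{whenever }(x,h)\in\omega,\ (y,h')\in\omega'\text{ and }|x-y|<1 .
\]
The \emph{particles} are the red points above zero and the blue points below zero. Integrating out all other points gives the factor $\exp(-\int a\,d\bar\lambda)$. Hence, by \eqref{eq:product}, the particles, ordered by decreasing $|h|$, form a sample $\eta$ of the steady state. The law $\PP$ is invariant under exchanging the colors and negating the heights.

Let $\Phi_A$ be the largest red height over $A$ and $\Psi_A$ the smallest blue height over $A$. Put
\[
 \Phi(y)=\Phi_{B(y)},\qquad\Psi(x)=\Psi_{B(x)},\qquad V(h)=\int_0^he^{-\mu s_-}ds .
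\]
The function $\Phi$ is our interface. Let $y+X(y)$ and $x+X'(x)$ be the locations of the points attaining $\Phi(y)$ and $\Psi(x)$. Given $\omega$, the blue points are Poisson with their original intensity restricted to $\{h>\Phi(y)\}$, and the symmetric statement holds for red. The law of $\omega$ has a density proportional to $\exp(-\int V(\Phi(y))dy)$ with respect to its Poisson law. Note that $V$ is convex and $0<V'\le1$.

We need two identities. Let $a\ge0$, and let $Z\ge0$ not depend on the red points over the $x$-support of $a$. The Mecke formula gives
\begin{equation}\label{eq:mecke}
 \E\Big[Z\!\int\! a(y+X(y),y,\Phi(y))dy\Big]
 =\iiint_{|x-y|<1}\!\!a(x,y,t)e^{-\mu t_+}\E\big[Z\1_{\Phi(y)<t<\Psi(x)}\big]dx\,dy\,dt .
\end{equation}
Its blue counterpart has $a(x,x+X'(x),\Psi(x))dx$ on the left and $e^{-\mu t_-}$ on the right.

Next, let $\tilde q=\E[q\mid\omega]=\eta^\ttR-\mu^{-1}(1-V'(\Phi))dy$. For bounded $u$, set
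\[
 J[u]=\int\big(u(y+X(y))-u(y)\big)V'(\Phi(y))\,dy,\qquad \delta[u]=J[u]+\mu\tilde q[u].
\]
Raising each red point $p=(x_p,h_p)$ by $su(x_p)$ multiplies the Poisson law by
$\exp(-s\int u-\mu\sum_p[(h_p-su(x_p))_+-(h_p)_+])$. Differentiating at $s=0$ gives
\begin{equation}\label{eq:ward}
 \E\big[\delta[u]F\big]=\E\sum_{p\in\omega}u(x_p)\partial_pF,\qquad\partial_p=\partial/\partial h_p .
\end{equation}
Here $F(\omega)\in L^2$ is Lipschitz, for the supremum norm, in the heights over the support of $u$. The sum denotes its derivative along the displacement.

\subsection{Log-Concavity and Moment Bounds}

Divide $\T$ into cubic \emph{cells} of side $\eps=2^{-n}$, with $\eps^d\le\mu/2$ and $\eps\sqrt d<1/4$. Let $(x_i,h_i)$ be the highest red point over cell $i$. The \emph{shape} of the cell is its red configuration lowered by $h_i$. Let $\cF_\eps$ be generated by all the shapes. Given $\cF_\eps$, the configuration $\omega$ is described by the finite vector $h=(h_i)$.

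\begin{lemma}\label{lem:lc}
Given $\cF_\eps$, the vector $h$ has a density proportional to $e^{-H}$, where
\[
 H(h)=\int V(\Phi(y))dy+\mu\sum_{p\in\omega}(h_p)_+-\eps^d\sum_ih_i
\]
is finite and convex. For $G\in L^2$, we have $\E[G\mid\cF_\eps]\to\E G$ in $L^2$ as $\eps\to0$.
\end{lemma}

\begin{proof}
The density follows from the change of measure above \eqref{eq:ward}, with $u$ the indicator of a cell. Each $\Phi_A$ is a maximum of affine functions of $h$, so $H$ is convex.

The $\sigma$-fields $\cF_\eps$ decrease as $\eps\to0$. It suffices to show that their intersection is trivial under the Poisson law, since it is then trivial under $\PP$. Let $f\ge0$ have compact support in $\T\times\R$. Under the Poisson law, the conditional expectation of $e^{-\omega[f]}$ is a product of independent factors in $[0,1]$, one for each cell. Whatever the shape, $h_i$ exceeds a fixed level with conditional probability at most $C_\mu\eps^d$. So each factor has variance at most $C_\mu^2\eps^{2d}$, and the variance of the product tends to zero. The functions $e^{-\omega[f]}$ span a dense subspace of $L^2$.
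\end{proof}

Put $\sigma=1+\E|\Phi(0)|$, and
\[
 \Omega_r=1+\sup\{|\Phi_A-\Phi(0)|:\ A=B(x,1/8),\ |x|\le r\}.
\]

\begin{lemma}\label{lem:moments}
We have $\sigma\lesssim\mu^{-1/2}$. For fixed $r$, the variables $\Omega_r$, $\sup_{|x|\le r}|\Psi(x)-\Phi(0)|$ and $\Phi(0)/\sigma$ have exponential tails, uniformly in $\mu$ and $L$.
\end{lemma}

\begin{proof}
By \eqref{eq:mecke} and its counterpart, $\Phi(0)$ and $\Psi(0)$ have the densities $e^{-\mu t_+}\varkappa(t)$ and $e^{-\mu t_-}\varkappa(t)$, where
\begin{equation}\label{eq:contact}
 \varkappa(t)=\int_B\PP(\Phi(0)<t<\Psi(x))dx\le|B| .
\end{equation}
Thus $\E\Phi(0)_+=\E[\Psi(0)_+e^{-\mu\Psi(0)_+}]\le\E\Psi(0)_+$. For any ball $A$, the conditional law of $\omega'$ shows that
\begin{equation}\label{eq:exp}
 \int_A\big(V(\Psi_A)-V(\Phi(y))\big)_+dy\quad\text{is a standard exponential variable.}
\end{equation}
Taking $A=B$ gives $\E\int_B(\Psi(0)_+-\Phi(y)_+)_+dy\le1$. These facts imply
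\[
 |B|\,\E\big[\Psi(0)_+(1-e^{-\mu\Psi(0)_+})\big]\le1,\qquad
 \E\int_B|\Psi(0)_+-\Phi(y)_+|dy\le2 .
\]
By symmetry, $\E\int_B|\Psi(0)-\Phi(y)|dy\le4$. Stationarity and the triangle inequality now bound the means of $|\Psi(0)-\Phi(0)|$ and $\int_{B(0,1/2)}|\Phi(y)-\Phi(0)|dy$. It also follows that $\sqrt\mu\,\Phi(0)$ is tight.

Let $A,A'\subset B(0,1/2)$ be balls of radius $1/16$. By \eqref{eq:exp}, $(\Psi_A-\Phi(0))_+$ is tight. By symmetry so is $(\Psi(0)-\Phi_{A'})_+$. Hence the positive variable $Y=\Psi_A-\Phi_{A'}$ is tight. The probability $\PP(Y>t\mid\cF_\eps)$ is proportional to $\int e^{-H_t(h)}dh$, where $H_t$ is $H$ with $\Phi(y)$ replaced by $\max(\Phi(y),\Phi_{A'}+t)$ for $y\in A$. This is jointly convex in $(h,t)$. Marginals of log-concave functions are log-concave \cite{Pr}, so Lemma~\ref{lem:lc} shows that $\PP(Y>t)$ is log-concave in $t$. It equals $1$ at $0$ and is at most $1/2$ at some constant. Therefore it decays exponentially. Since $\Phi_A-\Phi_{A'}\le Y$, a finite chain of such balls gives the first two tail bounds.

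In the same way, $\PP(\Psi_A>t)$ is log-concave. It is at least $1/2$ at $t=0$, because $\Phi_A<\Psi_A$ and $\Phi_A$ has the law of $-\Psi_A$. So if it is at most $1/4$ at $b$, then it is at most $2^{-t/b}$ for $t\ge b$. We may take $b=C\mu^{-1/2}$, and also $b=C\sigma$. With the symmetric bound for $\Phi_A$, this proves the remaining claims.
\end{proof}

Given $\omega'$, the red points below $\Psi$ are Poisson with intensity between $e^{-\mu\Psi_+}$ and $1$. So a bounded set carries $O(\sigma)$ particles, and $O(1+t)$ red points above the level $\Phi(0)-t$. Also $e^{\mu|\Phi(0)|}=O(1)$. We use these facts freely.

\subsection{Variance Bounds}

A \emph{local functional} of range $r$ is a function $g$ of the red points over $B(0,r)$. The function may depend on $\mu$, but $r$ may not. Let $g(z)$ be its translate to $z$. If $g$ is locally absolutely continuous under a common shift of all heights, we call the derivative $\dot g$.

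Let $\E_\Lambda$ denote conditional expectation given the red points not over the cube $\Lambda$, and let $\Lambda^+=\Lambda+B$. The conditional density is proportional to $\exp(-\int_{\Lambda^+}V(\Phi))$. So $\E_\Lambda g$ is local, and differentiation gives
\begin{equation}\label{eq:derivs}
\begin{aligned}
 (\E_\Lambda g)^{\textstyle\cdot}&=\E_\Lambda\dot g-\Cov_\Lambda\Big(g,\ \mu\eta^\ttR(\Lambda)+\int_{\Lambda^+}(V'(\Phi)-1)\Big),\\
 \partial_\mu\E_\Lambda g&=\E_\Lambda\partial_\mu g-\Cov_\Lambda\Big(g,\ \sum_{x_p\in\Lambda}(h_p)_++\int_{\Lambda^+}\partial_\mu V(\Phi)\Big).
\end{aligned}
\end{equation}
The second arguments of the covariances are $O(\mu\sigma)$ and $O(\sigma^2)$ respectively. If $\E_\Lambda g=0$ for a fixed cube $\Lambda$, then distant translates of $g$ are orthogonal, and $S_g\lesssim\|g\|_2^2$. The next theorem needs no such centering. It is proved in Appendix~\ref{app:var}.

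\begin{theorem}\label{thm:var}
For a local functional $g$ of range $r$ with shift derivative $\dot g$,
\[
 \sup_kS_g(k)\le C_r\big(\|g\|_4^2+\mu^{-1}\|\dot g\|_4^2\big).
\]
\end{theorem}

\begin{corollary}\label{cor:var}
We have $|\E\Phi(0)|\lesssim\mu\sigma^2$, and
\begin{gather*}
 S_\Phi(k)\lesssim1+\frac1{\mu+|k|^2},\qquad S_J(k)\lesssim|k|^2,\\
 S_{q-\tilde q}(k)\lesssim\sigma,\qquad S_{\tilde q-\Phi}(k)\lesssim\sigma^2+\frac{|k|^2}\mu .
\end{gather*}
Moreover, $\sigma^2\lesssim\mu^{-1/2}$ if $d=1$, $\sigma^2\lesssim\log(1/\mu)$ if $d=2$, and $\sigma\lesssim1$ if $d\ge3$.
\end{corollary}

\begin{proof}
Apply the theorem to $\Phi(0)$, and to $\Phi(x)-\Phi(0)$ with $|x|\le1$. This gives $S_\Phi\lesssim1/\mu$ and $|e^{ik\cdot x}-1|^2S_\Phi(k)\lesssim1$. For $S_J$, apply it to $(e^{ik\cdot X}-1)V'(\Phi)$. The bound on $S_{q-\tilde q}$ is a conditional Poisson variance.

Let $F(t)=(e^{\mu t_+}-1)/\mu$ and $Z[u]=\eta^\ttR[u]-\int u(y+X)F(\Phi)dy$. Then
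\begin{equation}\label{eq:qphi}
 (\tilde q-\Phi)[u]=Z[u]+\int\big(u(y+X)-u(y)\big)F(\Phi)dy+\int u\,\frac{e^{\mu\Phi}-1-\mu\Phi}\mu\,dy .
\end{equation}
If $u$ is supported in $\Lambda$, then $\E_\Lambda Z[u]=0$. Indeed, $\PP(\Psi(x)>t\mid\omega)=e^{-A(t)}$ with $A'(t)=|\{y\in B(x):\Phi(y)<t\}|$ for $t>0$. By \eqref{eq:mecke}, the claim reduces to the integration by parts
\[
 \int_0^\infty F(t)e^{-\mu t}A'(t)e^{-A(t)}dt=\int_0^\infty e^{-\mu t}e^{-A(t)}dt .
\]
Splitting $e_k$ over unit cubes gives $S_Z\lesssim\sigma^2$. By the theorem, the other two terms of \eqref{eq:qphi} have structure factors at most $C|k|^2/\mu$ and $C$. Taking means with $u=1$ bounds $\E\Phi(0)$.

Finally, fix $f\in C_c^\infty$ with $\int f=1$. Then $\Phi(0)-\Phi[f]=O(1)$, and summing the bound on $S_\Phi$ against $|\hat f|^2$ bounds $\sigma^2$.
\end{proof}

In particular $\mu\sigma^2\lesssim\sqrt\mu$ in every dimension. Call a local functional \emph{tame} if it is locally absolutely continuous in the shift and in $\mu$, and
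\[
 g=O(1),\qquad\dot g=O(\mu\sigma),\qquad\partial_\mu g=O(\sigma^2).
\]
Tame functionals form an algebra. By \eqref{eq:derivs} it is stable under every $\E_\Lambda$. By Theorem~\ref{thm:var} its members have bounded structure factors.

\begin{lemma}\label{lem:limit}
If $g$ is tame, then $\E g$ converges as $\mu\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the sum of $|h|$ over all particles. The laws $\PP$ form an exponential family in $\mu$ with statistic $-\mathcal A$. Therefore $\Var\mathcal A=-\frac d{d\mu}\E\mathcal A$, and by stationarity
\[
 \Big|\frac d{d\mu}\E g\Big|=\big|\E\partial_\mu g-L^{-d}\Cov(g[1],\mathcal A)\big|
 \lesssim\mu^{-1/2}+(L^{-d}\Var\mathcal A)^{1/2}.
\]
We have $L^{-d}\E\mathcal A\lesssim\sigma^2\lesssim\mu^{-1/2}$. By Cauchy--Schwarz, $\E g$ varies by at most $C\mu^{1/4}$ on $[\mu,2\mu]$. Let $L\to\infty$ and sum over dyadic intervals.
\end{proof}

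\subsection{Linearization of the Matching Current}

Call a tame functional \emph{regular} if it is Lipschitz in the heights for the supremum norm, with a gradient $(\partial_pg)$ such that
\[
 \Gamma_b(g):=\sum_p|\partial_pg|\,(1+|h_p-\Phi(0)|)^b=O(1)\quad\text{for every }b\ge0 .
\]
One example is $\Phi(x)-\Phi(0)$. Another is $\E_\Lambda g$, for $g$ bounded, tame and determined by the points over $\Lambda$; see \eqref{eq:grad}. The response of a regular $g$ to a tilt is $\theta_g=\sum_px_p\partial_pg\in\R^d$. Let $v$ be bounded and supported in a cube $\Lambda$, with $v(x)=x$ on the range of $g$. Then \eqref{eq:ward} gives
\begin{equation}\label{eq:theta}
 \E_\Lambda\big(\theta_g-g\,\delta[v]\big)=0,\qquad g\,\delta[v]=gJ[v]+O(\mu\sigma).
\end{equation}
Since $gJ[v]$ is tame, $\E\theta_g$ converges as $\mu\to0$.

Put $\Pi_\ell=\mathrm{Id}-\E_{\Lambda_{\ell+2}}$. The following theorem is the main estimate of the paper. It says that, when the mean response to a tilt vanishes, fluctuations at all large scales are controlled by fluctuations in a box with frozen exterior. It is proved in Appendix~\ref{app:two}.

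\begin{theorem}\label{thm:two}
There is a constant $C$ depending only on $d$ such that, for every regular $g$ with $\E\theta_g\to0$,
\[
 \Lim S_g(k)\le C\limsup_{\ell\to\infty}\ \limsup_{\mu\to0}\ \ell^{-d}\,\|\Pi_\ell\,g[1]\|_2^2 .
\]
\end{theorem}

\begin{theorem}\label{thm:lin}
There is $D\in(0,\infty)$ with the following property. For every $\alpha>0$ there are a cube $\Lambda$ and a uniformly bounded $\R^d$-valued local functional $\zeta$, with $\E_\Lambda\zeta=0$, such that
\[
 \limsup_{\mu\to0}\Var\big(\delta[u]-\Phi[\mu u-D\Delta u]-\zeta[\nabla u]\big)\le\alpha
\]
for every family of smooth functions $u$ with $\mu\|u\|_2^2+\|\nabla u\|_2^2\le1$ and $\|\Delta u\|_2\to0$.
\end{theorem}

\begin{proof}
The current $j=X(0)V'(\Phi(0))$ is bounded and tame. Define
\[
 j_m=j[\1_{\Lambda_m}],\qquad\xi_m=\Pi_mj_m,\qquad g_m=m^{-d}(j_m-\xi_m).
\]
The functional $g_m$ is regular.

\emph{Step 1: $g_m$ has small fluctuations in boxes.} We work with one component. By Lemma~\ref{lem:limit} and Theorem~\ref{thm:var}, the limits $b_m=\lim_{\mu\to0}m^{-d}\E\xi_m^2$ exist and are bounded in $m$. Moreover,
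\[
 \|\Pi_mj[1]-\xi_m\|_2^2\le\Var j[\1_{\Lambda_{m+4}\setminus\Lambda_m}]\lesssim m^{d-1}.
\]
For $\ell>m$, let $Z=m^{-d}\xi_m[\1_{\Lambda_{\ell-m}}]$. Then $\Pi_\ell g_m[1]=\Pi_\ell j[1]-Z$, up to a boundary term of second moment at most $C_m\ell^{d-1}$.

Translates of $\xi_m$ by distinct points of $(m+4)\mathbb Z^d$ are orthogonal. Averaging over translates of this grid gives $\E Z^2\le\ell^d(m+4)^dm^{-2d}\E\xi_m^2$. For $z\in\Lambda_{\ell-m}$, we have
\[
 \E\big[\Pi_\ell j[1]\,\xi_m(z)\big]=\E\big[j[1]\,\xi_m(z)\big]=\E\big[\Pi_mj[1]\,\xi_m\big].
\]
Expanding the square, we obtain
\[
 0\le\limsup_{\mu\to0}\ell^{-d}\|\Pi_\ell g_m[1]\|_2^2\le b_\ell-b_m+Cm^{-1/2}+C_m\ell^{-1/2}.
\]
So $\liminf b_\ell\ge\limsup b_m$, and the sequence converges. The right side therefore vanishes as $\ell\to\infty$ and then $m\to\infty$.

\emph{Step 2: removing the tilt.} By the symmetries of the cube, the matrix $\lim_{\mu\to0}\E\theta_{g_m}$ is a multiple $c_m$ of the identity. Let $\gamma$ be the vector with components $\Phi(\mathbf n_i)-\Phi(0)$. Then $\gamma[1]=0$, and $\E\theta_\gamma$ is the identity. Theorem~\ref{thm:two}, applied to each component, gives
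\[
 \alpha_m:=\Lim S_{g_m-c_m\gamma}(k)\longrightarrow0\qquad(m\to\infty).
\]
Put $\zeta=m^{-d}\xi_m$ and $R_m[u]=\delta[u]-\Phi[\mu u-c_m\Delta u]-\zeta[\nabla u]$. Then
\begin{align*}
 R_m[u]={}&\mu(\tilde q-\Phi)[u]+(g_m-c_m\gamma)[\nabla u]\\
 &+\big(J[u]-j[\nabla u]\big)+(j-m^{-d}j_m)[\nabla u]+c_m\big(\gamma[\nabla u]+\Phi[\Delta u]\big).
\end{align*}
For $|k|\le1$, each term in the second line has structure factor at most $C_m|k|^4$. This follows from Taylor's formula, Theorem~\ref{thm:var} and the bound on $S_\Phi$. The first term contributes at most $C(\mu^2\sigma^2+\mu|k|^2)$. With Corollary~\ref{cor:var} for large $k$, we get
\begin{equation}\label{eq:Rm}
 \Lim\frac{S_{R_m}(k)}{\mu+|k|^2}\le C\alpha_m,\qquad S_{R_m}(k)\le C_m(\mu+|k|^2)(1+|k|^2).
\end{equation}

\emph{Step 3: the constant.} By \eqref{eq:ward},
\[
 L^{-d}\E\big[\delta[e_k]\Phi[e_{-k}]\big]=\E e^{ik\cdot X(0)}=1+O(|k|).
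\]
Corollary~\ref{cor:var} gives $S_\delta(k)\lesssim\mu+|k|^2$. So $(\mu+|k|^2)S_\Phi(k)$ is bounded below, as well as above, for small $k$. We also have $\int|\E[\zeta\Phi(y)]|dy\le C_m$. Indeed, the integrand vanishes for distant $y$, and for the other $y$ we may subtract the value of $\Phi$ at a fixed distant point. Pairing the definition of $R_m[e_k]$ with $\Phi[e_{-k}]$ now yields
\[
 \Lim\big|1-(\mu+c_m|k|^2)S_\Phi(k)\big|\le C\sqrt{\alpha_m}.
\]
Let $1/D\in(0,\infty)$ be a limit point of $|k|^2S_\Phi(k)$ as first $\mu\to0$ and then $k\to0$. Then $|1-c_m/D|\le C\sqrt{\alpha_m}$, so $c_m\to D$.

Thus \eqref{eq:Rm} holds with $c_m$ replaced by $D$ in the definition of $R_m$. Choose $m$ large and sum \eqref{eq:Rm} against $|\hat u|^2$. The frequencies $|k|>k_0$ contribute at most $C_{m,k_0}\|\Delta u\|_2^2$, which tends to zero.
\end{proof}

\section{The Matching Process on Euclidean Domains}\label{sec:euclid}

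On $\R^d$ we use the pathwise construction of \cite[Section 3]{M}. An initial state is any locally finite ordered configuration with no compatible pair.

\subsection{Uniqueness of the Stationary Regime}\label{sec:unique}

A boundary condition in the sense of \cite[Section 2.4]{M} suppresses the arrivals that are compatible with a fixed configuration outside the domain. The measure defined there is \eqref{eq:product} for the remaining arrivals.

\begin{theorem}\label{thm:unique}
For every $d\ge1$ and $\mu>0$, the process on $\R^d$ has exactly one stationary law $\pi_\mu$. From any initial state, the law of $\eta_t$ converges to $\pi_\mu$ in total variation on bounded sets. The stationary processes on large tori, and on compact domains exhausting $\R^d$ with arbitrary boundary conditions, converge in the same sense to the stationary process on $\R^d$, jointly at any finite set of times. In particular, $\pi_\mu$ is invariant under isometries and under exchange of the colors.
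\end{theorem}

\begin{proof}
Take two systems of these kinds, both with unit arrival rates on $B(0,R+1)$, and give them the same arrivals there. A particle waiting in both systems has the same reneging clock in both. A \emph{discrepancy} is a particle in $B(0,R)$ that waits in only one of them. We regard the initial particles of the two systems as distinct, so that common particles have the same order.

Consider an arrival in $B(0,R-1)$ that the two systems treat differently. In at least one system it is matched with a discrepancy. This discrepancy disappears, and at most one new discrepancy appears, within distance $2$. So each discrepancy moves at rate at most $|B|$, by at most $2$, and dies at rate at least $\mu$. An arrival in $B(0,R+1)\setminus B(0,R-1)$ creates at most two discrepancies, outside $B(0,R-2)$. Other arrivals have no effect on $B(0,R)$.

Choose $b>0$ with $|B|(e^{2b}-1)=\mu/2$. Let $m(t)$ be the expected sum of $e^{-b|x|}$ over the discrepancies, given the initial states. Gronwall's inequality yields
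\[
 m(t)\le e^{-\mu t/2}m(0)+C_\mu R^{d-1}e^{-bR},\qquad m(0)<\infty .
\]
The probability of a disagreement on a bounded set $A$ is at most $C_Am(t)$. Let $t\to\infty$ and then $R\to\infty$. This shows that the finite-volume steady states have a common local limit $\pi_\mu$, which attracts every initial state on $\R^d$.

Now start from $\pi_\mu$ and from a finite-volume steady state. They can be coupled to agree on $B(0,R)$ with probability tending to one. On this event we identify their particles there, so that $m(0)=0$. The same bound gives the convergence at finitely many times, and hence the stationarity of $\pi_\mu$.
\end{proof}

On a torus the same coupling never increases the total number of discrepancies. Let $P_t$ be the semigroup there. If $\eta'$ is obtained from $\eta$ by deleting $n$ particles, then
\begin{equation}\label{eq:lip}
 |P_tq[f](\eta)-P_tq[f](\eta')|\le n\|f\|_\infty\qquad(t\ge0).
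\end{equation}

\subsection{The Limit of Vanishing Reneging}

For the stationary process, define
\[
 f_\mu(x)=\mu^{(d+2)/4}f(\sqrt\mu\,x),\qquad Y^\mu_t(f)=q_{t/\mu}[f_\mu].
\]

\begin{theorem}[Main theorem]\label{thm:main}
For each $d\ge1$ there is $D\in(0,\infty)$ such that the following hold for the stationary process on $\R^d$ as $\mu\to0$.
\begin{enumerate}
\item[(a)] The family $(Y_t^\mu(f):t\in\R,\ f\in C_c^\infty(\R^d))$ converges in finite-dimensional distributions to the stationary solution of \eqref{eq:she}. This is the centered Gaussian family with
\[
 \E[Y_s(f)Y_t(g)]=\int_{\R^d}\frac{e^{-|t-s|(1+D|k|^2)}}{1+D|k|^2}\,\hat f(k)\overline{\hat g(k)}\,\frac{dk}{(2\pi)^d}.
\]
\item[(b)] Let $d\le2$. Put $v_\mu=1/(2\sqrt{D\mu})$ if $d=1$, and $v_\mu=\log(1/\mu)/(4\pi D)$ if $d=2$. For every bounded Borel set $A$,
\[
 v_\mu^{-1/2}\big(\eta^\ttR(A),\eta^\ttB(A)\big)\Longrightarrow|A|\,(N_+,N_-),
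\]
where $N$ is standard normal. The probability that $A$ contains both colors tends to zero.
\item[(c)] The density of waiting particles satisfies \eqref{eq:density}.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:unique} and the uniform moment bounds, we may work on $\T$ and let $L\to\infty$ first. Schwartz functions are periodized. The constant $D$ is that of Theorem~\ref{thm:lin}. Part (a) shows that it does not depend on the ultrafilter.

\begin{proof}[Proof of (a)]
Let $\mathcal L$ be the generator, $\mathsf A=D\Delta-1$, and $f$ a Schwartz function. Put
\[
 u=f_\mu/\mu,\qquad w=\mu u-D\Delta u=-(\mathsf Af)_\mu,\qquad \beta=\mathcal Lq[u]+q[w].
\]
Then $\mu\|u\|_2^2+\|\nabla u\|_2^2\lesssim1$ and $\|\Delta u\|_2\to0$. Also $\E\beta=0$. By Corollary~\ref{cor:var},
\begin{equation}\label{eq:L2}
 \Var(q-\Phi)[f_\mu]\lesssim\mu\sigma^2\|f\|_{H^1}^2\to0,\qquad\|Y_t^\mu(f)\|_2\lesssim\|f\|_{H^1}.
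\end{equation}
Dynkin's formula gives a martingale $M(f)$ with
\begin{equation}\label{eq:dynkin}
 Y_t^\mu(f)-Y_0^\mu(f)-\int_0^tY_s^\mu(\mathsf Af)ds-M_t(f)=\mu\int_0^{t/\mu}\beta(\eta_s)ds .
\end{equation}
We first show that the right side tends to zero in $L^2$.

A blue arrival at $y$ removes the red particle at $y+X(y)$ if $\Phi(y)>0$, and waits otherwise. Red arrivals behave symmetrically. Hence $-\mathcal Lq[u]=\delta[u]+U+\mu(q-\tilde q)[u]$, where
\[
 U=\int\big(u(x)-u(x+X')\big)\1_{\Psi(x)<0}\,dx-\int\big(u(y+X)-u(y)\big)e^{\mu\Phi}\1_{\Phi(y)<0}\,dy .
\]
Split the first integral according to the unit cube containing $x$, and the second according to the unit cube containing $y+X$. By \eqref{eq:mecke} and its counterpart, each piece of $U$ has mean zero given all points, of both colors, at distance more than one from its cube. Likewise $\zeta$ has mean zero given all points at distance more than one from $\Lambda$. The reason is that the conditional law of those blue points does not involve the red points over $\Lambda$.

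Fix $\alpha>0$. Theorem~\ref{thm:lin} and \eqref{eq:L2} now give
\[
 \beta=\sum_A\beta_A+\beta',\qquad\limsup_{\mu\to0}\|\beta'\|_2^2\le C\alpha .
\]
Here $A$ runs over unit cubes. Each $\beta_A$ depends on the points in a fixed neighborhood of $A$, has mean zero given the points outside it, and is bounded by $C_\alpha\sup|\nabla u|$ over that neighborhood. Taking $\alpha=1$ shows that $\|\beta\|_2\lesssim1$.

For $s\le t/\mu$, consider
\[
 Z_s=\int_0^sP_r\beta\,dr=P_sq[u]-q[u]+\int_0^sP_rq[w]\,dr .
\]
The first expression gives $\|Z_s\|_2\lesssim1/\mu$. By the second and \eqref{eq:lip}, deleting a particle changes $Z_s$ by at most $C\mu^{(d-2)/4}$. Deleting the $O(\sigma)$ particles in the neighborhood of $A$ makes $Z_s$ orthogonal to $\beta_A$. Since $\sum_A\|\beta_A\|_\infty\le C_\alpha\mu^{-d/4}$,
\[
 \mu\,|\E[\beta Z_s]|\le C\|\beta'\|_2+C_\alpha\sigma\sqrt\mu .
\]
The second moment of the right side of \eqref{eq:dynkin} is $2\mu^2\int_0^{t/\mu}\E[\beta Z_s]ds$. It tends to zero, because $\sigma\sqrt\mu\to0$ and $\alpha$ is arbitrary.

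The jumps of $M(f)$ are at most $\|f_\mu\|_\infty\to0$. Each arrival changes $q$ by a unit mass within distance one. So the predictable quadratic variation grows at rate $2\|f\|_2^2+o(1)+(\eta^\ttR+\eta^\ttB)[f_\mu^2]$. The last term has mean at most $C\mu\sigma\to0$. By polarization and the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, any finite family of the $M(f)$ converges to Brownian motions with covariance $2t\int fg$.

Finally, take a partition $-T=t_0<\dots<t_n=t$ of mesh $\tau\le1$. Apply \eqref{eq:dynkin} on $[t_i,t_{i+1}]$ to $f_i=e^{(t-t_i)\mathsf A}f$, and sum over $i$. We have $f_{i+1}-f_i=-(t_{i+1}-t_i)\mathsf Af_i$ up to a quadratic error in $H^1$. By \eqref{eq:L2} and \eqref{eq:dynkin}, increments of $Y^\mu(\mathsf Af_i)$ over time $\tau$ have $L^2$ norm at most $C\sqrt\tau+o(1)$. Therefore
\[
 \limsup_{\mu\to0}\Big\|Y_t^\mu(f)-\sum_i\big(M_{t_{i+1}}(f_i)-M_{t_i}(f_i)\big)\Big\|_2\le Ce^{-T}+C_T\sqrt\tau .
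\]
Let $\tau\to0$ and $T\to\infty$. This proves joint convergence to the stochastic integrals $\sqrt2\int_{-\infty}^td\mathsf W_s[e^{(t-s)\mathsf A}f]$, which have the stated covariance.
\end{proof}

\begin{proof}[Proof of (b)]
Fix $f_0\in C_c^\infty$ with $\int f_0=1$. Put $f=v_\mu^{-1/2}f_0$ and $u=(\mu-D\Delta)^{-1}f$. By the choice of $v_\mu$,
\[
 \int fu=\mu\|u\|_2^2+D\|\nabla u\|_2^2\to1,\qquad\|\Delta u\|_2\lesssim\|f\|_2\to0 .
\]
Let $F=\Phi[f]-\E\Phi[f]$. By \eqref{eq:ward},
\[
 \E\big[\delta[u]e^{isF}\big]=is\,\E\Big[e^{isF}\int f(y)u(y+X(y))dy\Big]=is\,\E e^{isF}+o(1).
\]
The last step uses $\E\int|u(y+X(y))-u(y)|^2dy\le\|\nabla u\|_2^2$, which holds by stationarity.

Take $\zeta$ and $\Lambda$ from Theorem~\ref{thm:lin}. In the definition of $F$, replace $\Phi(y)$ for $y\in z+\Lambda^+$ by the value of $\Phi$ at a fixed point just outside that set. The resulting exponential is orthogonal to $\zeta(z)$. By Lemma~\ref{lem:moments},
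\[
 \big|\E[\zeta[\nabla u]e^{isF}]\big|\le C_\alpha|s|\int|\nabla u(z)|\int_{z+\Lambda^+}|f(y)|\,dy\,dz\le C_\alpha|s|\,\|\nabla u\|_2\|f\|_2\to0 .
\]
Theorem~\ref{thm:lin} thus gives $\E[Fe^{isF}]=is\,\E e^{isF}+o(1)$, locally uniformly in $s$. Solving this differential equation for the characteristic function shows that $F\Rightarrow N$. Since $\Phi(0)-\Phi[f_0]=O(1)$ and $\E\Phi(0)\to0$, we get $\Phi(0)/\sqrt{v_\mu}\Rightarrow N$.

Given $\omega$, the count $\eta^\ttB(A)$ is Poisson with mean
\[
 \int_A\mu^{-1}(1-e^{-\mu\Phi(y)_-})dy=|A|\Phi(0)_-+O(1).
\]
Given $\omega'$, the count $\eta^\ttR(A)$ is Poisson with mean $|A|\Phi(0)_++O(1)$. The Poisson fluctuations are $O(\sqrt\sigma)$, which is negligible. If both colors occur in $A$, then $|\Phi(0)|$ is bounded by one of the two oscillations in Lemma~\ref{lem:moments}. This event has vanishing probability.
\end{proof}

\begin{proof}[Proof of (c)]
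By symmetry and Corollary~\ref{cor:var},
\[
 \rho=2\mu^{-1}\E\big(1-e^{-\mu\Phi(0)_-}\big)=\E|\Phi(0)|+O(\mu\sigma^2).
\]
For $d\le2$, the variables $\Phi(0)/\sqrt{v_\mu}$ are bounded in $L^2$. Hence $\rho\sim\sqrt{2v_\mu/\pi}$, which is \eqref{eq:density}.

For $d\ge3$, let $f^R(x)=R^{-d}f_0(x/R)$. Corollary~\ref{cor:var} gives $\limsup_{\mu\to0}\E\Phi[f^R]^2\lesssim R^{2-d}$. For fixed $R$, the functional $|\Phi(0)-\Phi[f^R]|$ is tame, so its mean converges by Lemma~\ref{lem:limit}. Letting $R\to\infty$ shows that $\E|\Phi(0)|$ has a finite limit. By \eqref{eq:contact}, this limit is at least $1/(4|B|)$.
\end{proof}

\section{Conclusion and Future Work}

The FIFM process has no phase transition at any positive reneging rate. It becomes critical as $\mu\to0$, with length scale $\mu^{-1/2}$ and time scale $\mu^{-1}$. In this limit the colors segregate and the queues diverge if $d\le2$, while the mean sojourn time stays bounded if $d\ge3$.

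Three questions remain. We obtain $D$ as the limit of the local response coefficients $c_m$, and we have no closed form for $D$ or $\rho_0$. Theorem~\ref{thm:two} is qualitative, so we give no rate of convergence. Finally, our method starts from the product form and does not cover other policies, such as matching to the nearest waiting particle.

\appendix

\section{Vector Fields and Their Energy}\label{app:fields}

Fix $\eps$. A \emph{field} is a measurable family $w=(w_i)$ of functions of $\omega$, indexed by the cells, which is bounded and Lipschitz in $h$ for fixed shapes. Gradients of functions of $\omega$ are taken in $h$. For a red point $p$, let $w_p$ be the component of its cell. Let $i(y)$ be the cell of the point attaining $\Phi(y)$, and put $W(y)=w_{i(y)}$.

Let $a_i(y)$ be the largest height in cell $i$ over $B(y)$. Let $t_{ij}(y)=\delta_0(a_i(y)-a_j(y))\1_{a_i(y)=\Phi(y)}$, where $\delta_0$ is the Dirac mass. This measure in $h$ records \emph{ties} for the maximum. The Hessian of $H$ is the measure given by
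\begin{equation}\label{eq:hess}
 w^\top\nabla^2H\,w=\int V'(\Phi)\sum_{i<j}(w_i-w_j)^2t_{ij}(y)dy+\int V''(\Phi)W^2dy+\mu\sum_pw_p^2\,\delta_0(h_p).
\end{equation}
Its expectation is defined by integrating against the conditional density of $h$ and then over the shapes. The \emph{energy} of $w$ is
\[
 \cE(w)=\E\Big[\sum_i|\nabla w_i|^2+w^\top\nabla^2H\,w\Big].
\]

\begin{lemma}\label{lem:bochner}
Let $G\in L^2$ be locally Lipschitz in $h$. Then
\[
 |\E[w\cdot\nabla G]|\le\cE(w)^{1/2}\|G\|_2,\qquad
 (\Var G)^{1/2}\le\limsup_{\eps\to0}\sup_{\cE(w)\le1}\E[w\cdot\nabla G].
\]
The first bound only needs regularity in the coordinates $i$ for which $w_i\not\equiv0$.
\end{lemma}

\begin{proof}
This is the standard argument of \cite{CFM,BC}. Fix the shapes and put $\nabla^*w=w\cdot\nabla H-\operatorname{div}w$. Integration by parts gives
\[
 \E[w\cdot\nabla G]=\E[G\,\nabla^*w],\qquad
 \E(\nabla^*w)^2=\E\Big[\sum_{i,j}\partial_iw_j\,\partial_jw_i+w^\top\nabla^2H\,w\Big]\le\cE(w).
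\]
Equality holds in the last step when $w$ is a gradient. These formulas extend from smooth $H$ and smooth compactly supported $w$ by mollification and a cutoff. The first claim follows.

The functions $\nabla^*\nabla u$, $u\in C_c^\infty$, are dense among centered functions. Indeed, if $F$ is orthogonal to all of them, then $\varphi=Fe^{-H}$ solves $\Delta\varphi=-\operatorname{div}(\varphi\nabla H)$. So $F\in H^1_{\rm loc}$ and $\operatorname{div}(e^{-H}\nabla F)=0$. Testing with $\chi^2F$, for cutoffs $\chi\to1$, gives $\nabla F=0$.

Approximate $G-\E[G\mid\cF_\eps]$ by $\nabla^*\nabla u$, with $u$ chosen measurably from a countable dense family, and take $w$ proportional to $\nabla u$. This bounds $\E\Var(G\mid\cF_\eps)$. Now apply Lemma~\ref{lem:lc}.
\end{proof}

For a random function $Y$ on $\T$, write $\av{Y}=L^{-d}\,\E\int Y(z)dz$. From now on, $\eps\to0$ before all other limits. Put $a=4(d+1)$.

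\begin{lemma}\label{lem:poincare}
Fix $r\ge2$. There is a local functional $\Theta_0=O(1)$ with $\dot\Theta_0=0$. There are also weights $\Theta(z)=O(1)$, equal to $\Theta_0(z)$ outside an event whose probability vanishes as $\mu\to0$, with the following property. For every field with $\cE(w)\le L^d$, there is $\Xi\ge0$ with $\av{\Xi^2}\le C_r$ such that
\begin{gather*}
 |W(z)|\le\mu^{-1/2}\Theta(z)\Xi(z),\qquad |W(y)-W(z)|\le\Theta(z)\Xi(z)\quad(|y-z|\le r-1),\\
 |w_p-W(z)|\le\Theta(z)\Xi(z)\,(1+|h_p-\Phi(z)|)^a\quad(|x_p-z|\le r).
\end{gather*}
\end{lemma}

\begin{proof}
For given $z$, let
\[
 b=\Phi(z+(r+5)\mathbf n_1),\quad\Omega=\Omega_{r+7}(z),\quad Z=|\Phi(z)|+\Omega,\quad d_i=1+|h_i-b| .
\]
The level $b$ does not depend on the cells meeting $B(z,r+3)$. A unit ball contains three balls of radius $1/8$, no two of which meet the same cell. Hence, even after two cells are deleted, the interface on $B(z,r+4)$ stays within $\Omega$ of $\Phi(z)$.

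\emph{Step 1: one cell.} Let $|x_i-z|\le r+1$, and freeze everything except $t=h_i$. The conditional density is proportional to the log-concave function
\[
 \varrho(t)=\exp\Big(\eps^dt-A(t)-\mu\sum_{p\text{ in cell }i}(h_p)_+\Big)\le1 .
\]
Here $A(t)\ge0$ is the increase of $\int V(\Phi)$ caused by the cell. Since $V''=\mu V'$ on the negative axis, the energy on this line is at least
\[
 \cE_i=\int(w_i')^2\varrho+\mu\,w_i(0)^2\varrho(0)+\mu\int_{-\infty}^0w_i^2\varrho\,A' .
\]
There is $t_0\in[-Z,0]$ with $A(t_0)\le1$ and $w_i(t_0)^2\varrho(t_0)\le\cE_i/\mu$. If $A(0)\le1$, take $t_0=0$. Otherwise, average over the probability measure $\1_{A\le1}A'dt$, which lives on $[-Z,0]$.

We have $\varrho(t_0)\ge e^{-1-\mu Z}$, and $\varrho\ge\varrho(t_0)\varrho(t)$ between $t_0$ and $t$. So
\[
 w_i(t)^2\varrho(t)\le2\varrho(t_0)^{-1}\big(\mu^{-1}+|t-t_0|\big)\cE_i\lesssim\mu^{-1}e^{2\mu Z}d_i\,\cE_i .
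\]
Multiply by $\mu e^{-2\mu Z}d_i^{-3}$, integrate in $t$, and sum over $i$. This gives
\begin{equation}\label{eq:mass}
 \av{\Xi_0^2}\lesssim1,\qquad\Xi_0^2:=\mu e^{-2\mu Z}\sum_{|x_i-z|\le r+1}d_i^{-3}w_i^2 .
\end{equation}

\emph{Step 2: two nearby cells.} Let $K\ge K_0$ be an integer and $R=K^{d+1}$. The constant $K_0$ is large, and $c_0$ below is small. Let $\cG_K$ be the event that:
\begin{itemize}
\item $\Omega\le K$;
\item every ball of radius $c_0/K$ centered in $B(z,r+1)$ carries a red point above $b-R$;
\item at most $R^2$ red points over $B(z,r+3)$ are above $b-R$.
\end{itemize}
Let $\cB$ be the event that $Z>1/\mu$, or that some cell meeting $B(z,r+3)$ has two points above $-6/\mu$.

Suppose that $R\le1/\mu$ and that $\cG_K\setminus\cB$ occurs. Call two cells \emph{close} if their top points are over $B(z,r+2)$, above $b-R$, and at horizontal distance at most $4c_0/K$. For close $i,j$, freeze the other coordinates and let $(h_i,h_j)$ range over $Q=[b-R,b+R]^2$. The lower points of the two cells stay below $-2/\mu$ and play no role. Let $\varphi$ be the interface without these cells, and let $B_i=B(x_i)$. Define $t_*$ by
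\[
 \int_{B_i\cup B_j}\big(V(t_*)-V(\varphi)\big)_+=1 .
\]
On $B_i\cup B_j$ we have $|\varphi-b|\le2K$, and $V'\ge e^{-2}$ on $[b-R,\infty)$. So $|t_*-b|\le2K+C$, and $Q'=[t_*,t_*+1]^2\subset Q$. The set $\{\varphi<t_*\}$ has volume at least $1/(4K+C)$ in $B_i\cup B_j$. For small $c_0$, it has volume at least $c/K$ in $B_i\cap B_j$. Thus the ties in \eqref{eq:hess} have weight at least $c/K$ along the diagonal of $Q'$. Also, the conditional density $\varrho$ is at least $c\sup_Q\varrho$ on $Q'$.

A log-concave probability measure on a convex set of diameter $s$ has Poincar\'e constant at most $s^2/\pi^2$ \cite{FNT}. Combine this with the trace inequality in $Q'$. For $U=w_i-w_j$ we get
\[
 \int_QU^2\varrho\lesssim R^4\int_Q\big((\partial_iU)^2+(\partial_jU)^2\big)\varrho+R^2\int_{t_*}^{t_*+1}(U^2\varrho)(t,t)\,dt .
\]
Integrate over the frozen data for which this situation can occur, and sum over the pairs. The count in the third condition of $\cG_K$ is constant on $Q$. So each term $(\partial_iw_i)^2$ is used at most $R^2$ times, and
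\[
 \Big\langle\1_{\cG_K\setminus\cB}\sum_{i,j\text{ close}}(w_i-w_j)^2\Big\rangle\lesssim R^6 .
\]
By the second condition, any two cells with top points over $B(z,r+1)$ and above $b-R$ are joined by a chain of at most $CK$ close pairs. The cell $i(z)$ is one of them. Therefore
\begin{equation}\label{eq:chain}
 \av{\Xi_K^2}\lesssim R^7,\qquad\Xi_K:=\1_{\cG_K\setminus\cB}\max\{|w_i-W(z)|:|x_i-z|<r+1,\ h_i>b-R\}.
\end{equation}

\emph{Step 3: choice of the scale.} By Lemma~\ref{lem:moments}, outside probability $Ce^{-cK}$ we have $\Omega\le K$ and $|\Psi-b|\le K$ on $B(z,r+3)$. Outside probability $CK^{-c/\sqrt\mu}$ we have $e^{-\mu\Psi(z)_+}\ge K^{-1/2}$. Given $\omega'$, a cube of side $c/K$ then carries a Poisson number of red points, of mean at least $c\sqrt K$, at heights in $[\Psi(z)-R/2,\Psi(z)-2K]$. A union bound over such cubes and a Poisson upper tail give
\[
 \PP(\cG_K^c)\lesssim e^{-c\sqrt K}+K^{-c/\sqrt\mu}.
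\]
Let $K_*$ be the least $K\ge K_0$ such that $\cG_{K'}$ holds for all $K'\ge K$. It is local, invariant under height shifts, and $O(1)$. Moreover $\limsup_{\eps\to0}\PP(\cB)\lesssim e^{-c/\sqrt\mu}$. Set
\[
 \Theta_0=CK_*^{2a},\qquad\Theta=\Theta_0\big(1+\mu^{-1/2}e^{\mu Z}\1_\cB\big),\qquad
 \Xi^2=\Xi_0^2+\sum_{K\ge K_0,\ K^{d+1}\le1/\mu}K^{-2a}\Xi_K^2 .
\]
These have the required moments, by \eqref{eq:mass} and \eqref{eq:chain}.

For a point $p$ in cell $i$, take $K=\max(K_*,\lceil d_i\rceil)\lesssim K_*(1+|h_p-\Phi(z)|)$. If $\cB$ fails and $K^{d+1}\le1/\mu$, then $|w_i-W(z)|\le K^a\Xi$. In all cases, the definition of $\Xi_0$ gives
\[
 |w_i|\le\mu^{-1/2}e^{\mu Z}K^{3/2}\Xi,\qquad|W(z)|\lesssim\mu^{-1/2}e^{\mu Z}K_*^{3/2}\Xi .
\]
Both are at most $CK^a\Xi$ if $\cB$ fails and $K^{d+1}>1/\mu$. This proves the first and third bounds, the third with a factor $K_*^a$ to spare. The second follows because $|\Phi(y)-\Phi(z)|\le K_*$.
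\end{proof}

\section{Proof of Theorem \ref{thm:var}}\label{app:var}

Take a cube $\Lambda\supset B(0,r)$ and put $\tilde g=\E_\Lambda g$. Since $S_{g-\tilde g}\lesssim\|g\|_2^2$, it suffices to treat $\tilde g$. It depends on the exterior heights only through the conditional density. So it is locally Lipschitz, with
\[
 \partial_p\tilde g=-\Cov_\Lambda\Big(g,\int_{\Lambda^+}V'(\Phi(y))\1_{p\text{ attains }\Phi(y)}\,dy\Big).
\]
Let $b_0$ be the value of $\Phi$ at a fixed point outside $\Lambda^+$. For every $b\ge0$,
\begin{equation}\label{eq:grad}
 \sum_p|\partial_p\tilde g|(1+|h_p-b_0|)^b\le\E_\Lambda\Big[|g-\tilde g|\int_{\Lambda^+}(1+|\Phi(y)-b_0|)^bdy\Big].
\end{equation}
By Lemma~\ref{lem:moments}, $\|\Gamma_a(\tilde g)\|_3\lesssim\|g\|_4$. By \eqref{eq:derivs}, the shift derivative $\sum_p\partial_p\tilde g$ has $L^3$ norm at most $C(\|\dot g\|_4+\mu\sigma\|g\|_4)$.

Let $|f|\le1$ and $\cE(w)\le L^d$. Write $w_p=(w_p-W(z))+W(z)$. Lemma~\ref{lem:poincare} and H\"older's inequality give
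\[
 L^{-d}\E\big[w\cdot\nabla\tilde g[f]\big]
 \le\Big\langle\Theta\,\Xi\Big(\Gamma_a(\tilde g)+\mu^{-1/2}\Big|\sum_p\partial_p\tilde g\Big|\Big)\Big\rangle
 \lesssim\|g\|_4+\mu^{-1/2}\|\dot g\|_4 ,
\]
where we used $\sigma\lesssim\mu^{-1/2}$. Apply Lemma~\ref{lem:bochner} with $f$ the real and imaginary parts of $e_k$.\qed

\section{Proof of Theorem \ref{thm:two}}\label{app:two}

Let $f$ be the real or imaginary part of $e_k$, let $G=g[f]$, and let $\cE(w)\le L^d$. By Lemma~\ref{lem:bochner}, we must bound $L^{-d}\E[w\cdot\nabla G]$. We replace $w$ by a field supported in one box.

Fix $M\ge1$ and a large $\ell$. The estimates below hold uniformly in $w$, after the limits $\eps\to0$, $L\to\infty$, $\mu\to0$ and $k\to0$. The symbol $o(\cdot)$ refers to $\ell\to\infty$ with $M$ and $g$ fixed. In Steps 1 and 2 we use Lemma~\ref{lem:poincare} with $r=5$. There the constants depend only on $d$, provided that $\ell\ge\ell_0(M)$.

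Let $z_0$ be uniform on $\T$ and independent of everything else; $\E$ now includes the average over $z_0$. Put $\Lambda=z_0+\Lambda_\ell$ and $\Lambda'=z_0+\Lambda_{2\ell}$. Let $\chi(x)=\chi_0((x-z_0)/\ell)$, where $\chi_0\ge0$ is smooth, supported in $\Lambda_{1/2}$, and has integral one. For $i\in I=\{i:x_i\in\Lambda\}$, define
\[
 h^*=\max_{j\in I}h_j,\qquad\kappa_i=\min\Big(1,\Big(2-\frac{h^*-h_i}{\ell^2}\Big)_+\Big),\qquad n=\sum_{j\in I}\kappa_j^2,\qquad\alpha_i=\frac{\kappa_i^2}n .
\]
Let $\cW=\{i\in I:\kappa_i>0\}$, and let $T$ be the truncation of a real number to $[-M\ell,M\ell]$. The new field is
\[
 v_i=\chi(x_i)U_i,\qquad U_i=\kappa_iF(w_i),\qquad F(t)=\sum_{j\in I}\alpha_jT(t-w_j),
\]
with $U_i=0$ for $i\notin I$.

By Lemma~\ref{lem:moments} and a chain of unit steps, $\Phi$ and $\Psi$ stay within $\ell^2/4$ of $h^*$ on $\Lambda'$, except with probability smaller than any power of $\ell$. By the conditional Poisson law, $|\cW|=O(\ell^{d+2})$, and with probability $1-o(1)$,
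\begin{equation}\label{eq:count}
 c\ell^{d+2}\le n\le|\cW|\le C\ell^{d+2}.
\end{equation}

\emph{Step 1: the oscillation of $w$.} Let $\tilde W$ be the convolution of $W$ with a smooth probability density supported in $B$, and let $\bar w$ be its average over $\Lambda'$. Put
\[
 \tau(t)=\min(|t-\bar w|,M\ell),\qquad\bar\tau^2=\sum_j\alpha_j\tau(w_j)^2 .
\]
We claim that
\begin{equation}\label{eq:osc}
 \E\int_{\Lambda'}\big(\tau(W(z))^2+\bar\tau^2\big)dz\lesssim\ell^{d+2},\qquad
 \E\Big[\sum_{i\in\cW}\tau(w_i)^2+|\cW|\bar\tau^2\Big]\lesssim\ell^{d+4}.
\end{equation}
Since $\tau\le M\ell$, and the point counts involved have bounded moments on their natural scales, events of probability $o(1)$ may be discarded.

By Lemma~\ref{lem:poincare}, $|\nabla\tilde W|+|W-\tilde W|\lesssim\Theta\Xi$. The Sobolev--Poincar\'e inequality with exponent $2d/(d+1)$ and H\"older's inequality give
\[
 \int_{\Lambda'}|\tilde W-\bar w|^2\lesssim\ell^2\Big(\ell^{-d}\int_{\Lambda'}\Theta^{2d}\Big)^{1/d}\int_{\Lambda'}\Xi^2 .
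\]
Theorem~\ref{thm:var}, applied to $\Theta_0^{2d}$, shows that the bracket is bounded by a constant with probability $1-o(1)$. The difference $W-\tilde W$ is handled by
\[
 \min(\Theta\Xi,M\ell)^2\le\ell\,\Xi^2+M^2\ell^2\1_{\Theta^2>\ell}.
\]
This proves the bound on $\tau(W)$ in \eqref{eq:osc}.

We turn to the cells far below the interface. For $2<|x_i-z|<3$, neither $\Phi(z)$ nor $i(z)$ depends on $h_i$. Put
\[
 u_i=\min(|w_i-W(z)|,M\ell),\qquad t_0=\Phi(z)-3\ell^2,\qquad t_1=\Phi(z)-\ell^{1/(4a)}.
\]
Call the pair $(i,z)$ good if the interface without cell $i$ is above $t_1$ on $B(x_i,2)$, and the gap between the two highest points of the cell exceeds $|\Phi(z)|$. This condition does not involve $h_i$. For given $z$, the probability of a bad pair with $h_i>t_0$ is $o(1)$.

For a good pair and $h_i\in[t_0,t_1]$, the cell does not affect $\Phi$ and contains at most one particle. So the conditional density $\varrho$ of $h_i$ varies on this interval by a factor at most $e^{6\mu\ell^2}\le2$. Hence
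\[
 \int_{t_0}^{t_1}u_i^2\varrho\lesssim\ell^4\int_{t_0}^{t_1}\big((\partial_iw_i)^2+(\partial_iw_{i(z)})^2\big)\varrho+\ell^2\int_{t_1-1}^{t_1}u_i^2\varrho .
\]
Sum over $i$ and apply $\av{\cdot}$. The first term gives at most $C\ell^4$. For the second, let $n_1=O(\ell^{1/(4a)})$ count the cells in the annulus with $h_i>t_1-1$. Lemma~\ref{lem:poincare} gives
\[
 \sum_{i:\,t_1-1\le h_i\le t_1}u_i^2\le C\ell^{3/2}\Xi^2+M^2\ell^2n_1\1_{n_1\Theta^2>\ell},
\]
and the average of the right side is $o(\ell^2)$. The cells above $t_1$ contribute at most $M^2\ell^2n_1$. Altogether, $\langle\sum_{i:\,h_i>t_0}u_i^2\rangle\lesssim\ell^4$.

Now use $\tau(w_i)\le u_i+\tau(W(z))$, and average over $z$ in the annulus around $x_i$. Outside the discarded events, every $i\in\cW$ has $h_i>t_0$, and a given $z$ is used by at most $C\ell^2$ cells. This gives $\E\sum_{i\in\cW}\tau(w_i)^2\lesssim\ell^{d+4}$. The bounds involving $\bar\tau$ follow from \eqref{eq:count}.

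\emph{Step 2: $\cE(v)\lesssim\ell^d$.} We have $|T(s-t)|\le\tau(s)+\tau(t)$, $|F(t)|\le\tau(t)+\bar\tau$, and $|\nabla\kappa_j|\le2\ell^{-2}\1_{j\in\cW}$ almost everywhere. Writing $T_{ij}=T(w_i-w_j)$,
\[
 \nabla U_i=\kappa_i\sum_j\alpha_j\nabla T_{ij}+F(w_i)\nabla\kappa_i+\frac{2\kappa_i}n\sum_j\kappa_j\big(T_{ij}-F(w_i)\big)\nabla\kappa_j .
\]
Use Jensen's inequality in the first sum, Cauchy--Schwarz in the last, and $n\alpha_j\le1$. This yields
\[
 \sum_i|\nabla U_i|^2\lesssim\sum_{i\in I}|\nabla w_i|^2+\ell^{-4}\Big(\sum_{i\in\cW}\tau(w_i)^2+|\cW|\bar\tau^2\Big).
\]
By \eqref{eq:osc} and the average over $z_0$, its mean is at most $C\ell^d$.

The last two terms of \eqref{eq:hess} contribute at most $C\mu M^2\ell^{d+2}$ to $\cE(v)$, since the intensity of red points is at most one at every height. This vanishes as $\mu\to0$.

For the ties, integrate by parts in $h_i$ over the half-line on which $i(y)=i$. For any field $\tilde U$ this gives
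\begin{equation}\label{eq:trace}
 \E\sum_{i\ne j}\tilde U_i^2\,t_{ij}(y)=\E\sum_i\1_{i(y)=i}\big(\tilde U_i^2\,\partial_iH-2\tilde U_i\,\partial_i\tilde U_i\big),
\end{equation}
and $|\partial_{i(y)}H|\le C+\mu\eta^\ttR(B(y,2))$. First take $\tilde U_i=\1_{x_i\notin B(y)}$. This shows that ties involving a point other than the top of its cell have vanishing mass as $\eps\to0$. At any other tie in $I$ we have $h_i=h_j$ and $\kappa_i=\kappa_j$. Therefore
\[
 |v_i-v_j|\lesssim|w_i-w_j|+\ell^{-1}|U_i| .
\]
Only $y\in\Lambda$ matter. The first term contributes at most $C\ell^d$. By \eqref{eq:trace} with $\tilde U=U$, the second contributes at most
\[
 C\ell^{-2}\,\E\Big[\int_\Lambda\big(\tau(W(y))^2+\bar\tau^2\big)dy+\sum_i|\nabla U_i|^2\Big]\lesssim\ell^d .
\]

\emph{Step 3: $v$ acts on $G$ as $w$ does.} We show that
\begin{equation}\label{eq:pair}
 \big|\ell^{-d}\E[v\cdot\nabla G]-L^{-d}\E[w\cdot\nabla G]\big|\le C_gM^{-2/3}+o(1).
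\end{equation}
Use Lemma~\ref{lem:poincare} with $r$ at least the range of $g$. It gives $\av{|W\dot g|}\lesssim\sqrt\mu\,\sigma\to0$. So $L^{-d}\E[w\cdot\nabla G]$ may be replaced by
\begin{equation}\label{eq:mainterm}
 \Big\langle f\sum_p(w_p-W)\partial_pg\Big\rangle=\ell^{-d}\,\E\int\chi(z)f(z)\sum_p(w_p-W(z))\,\partial_pg(z)\,dz .
\end{equation}
The lemma and the regularity of $g$ also give
\begin{equation}\label{eq:ui}
 \Big\langle\Big(\sum_p|\partial_pg||w_p-W|\Big)^{3/2}+\sum_p|\partial_pg||w_p-W|^{3/2}\Big\rangle\le C_g .
\end{equation}

In $v\cdot\nabla G=\int_\Lambda f(z)\sum_pv_p\partial_pg(z)dz$ we may replace every $\kappa_i$ by $1$. Indeed, when $h^*-\Phi(z)\le\ell^2/4$, the error in the integrand is at most $CM\ell^{1-2a}\Gamma_a(g)(z)$. The opposite event is negligible. With $W=W(z)$, expand
\begin{align*}
 \chi(x_p)F(w_p)={}&\chi(z)F(W)+\chi(z)\big(F(w_p)-F(W)\big)+F(W)\nabla\chi(z)\cdot(x_p-z)+\mathrm{err}_p,\\
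 |\mathrm{err}_p|\le{}&C_g\ell^{-1}\big(M+|w_p-W|\big).
\end{align*}
The error term contributes $o(1)$ to $\ell^{-d}\E[v\cdot\nabla G]$. The first term multiplies $\dot g$, and vanishes as $\mu\to0$.

The second term produces \eqref{eq:mainterm}. To see this, let $\lambda(z)=\sum_j\alpha_j\1_{|W-w_j|>M\ell/2}\le1$. Then
\[
 |F(w_p)-F(W)-(w_p-W)|\le|w_p-W|\big(\lambda(z)+\1_{|w_p-W|>M\ell/2}\big).
\]
By \eqref{eq:osc}, $\ell^{-d}\E\int_\Lambda\lambda\lesssim M^{-2}$. By \eqref{eq:ui} and H\"older's inequality, the total error is at most $C_gM^{-2/3}+o(1)$.

The third term gives $\ell^{-d}\E\int\psi\cdot\theta_g\,dz$, where $\psi=fF(W)\nabla\chi$ is bounded by $CM$. Fix $R$. By Lemma~\ref{lem:poincare}, for $x\in\Lambda_R$,
\[
 \ell^{-d}\,\E\int|\psi(z+x)-\psi(z)|dz\le C_{M,R}\big(|k|+\ell^{-1}\big).
\]
Since $\psi$ is bounded and $\theta_g=O(1)$, we may replace $\theta_g(z)$ by its average over $z+\Lambda_R$, at a cost $o(1)$. By \eqref{eq:theta}, Theorem~\ref{thm:var} and the hypothesis $\E\theta_g\to0$, this average has $L^2$ norm at most $C_gR^{-d/2}$ in the limit $\mu\to0$. As $R$ is arbitrary, the third term is $o(1)$. This proves \eqref{eq:pair}.

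\emph{Step 4: conclusion.} The function $\E_{z_0+\Lambda_{\ell+2}}G$ does not depend on the coordinates in $I$, so we may subtract it from $G$. The difference involves $f$ only near $\Lambda$, where $f$ differs from $f(z_0)$ by at most $C_{\ell,g}|k|$. Lemma~\ref{lem:bochner} and Step 2 give
\[
 \ell^{-d}\,|\E[v\cdot\nabla G]|\le C\ell^{-d/2}\|\Pi_\ell\,g[1]\|_2+C_{\ell,g}|k| ,
\]
with $C$ depending only on $d$. Combine this with \eqref{eq:pair}, let $\ell\to\infty$, and then let $M\to\infty$.\qed

\end{document}
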